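# The pro-ℓ Grothendieck conjecture for non-isotrivial curves in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a non-isotrivial hyperbolic curve over a finitely generated field of characteristic $p$ is determined, up to Frobenius twist, by its geometrically pro-$\ell$ fundamental group, for any single prime $\ell\ne p$. The main step is a Torelli theorem, valid in every characteristic, which recovers a curve from the isogeny classes of the Jacobians of its cyclic étale covers. It also proves a conjecture of Voloch on complex curves.

## 1. Introduction

Let $K$ be a field of characteristic $p\ge 0$, and let $\mathbb L$ be a non-empty set of primes not containing $p$. For a hyperbolic curve $U/K$, let $\Delta_U$ be the maximal pro-$\mathbb L$ quotient of $\pi_1(U_{\bar K})$. The corresponding quotient of $\pi_1(U)$ is an extension
$$1\to\Delta_U\to\Pi_U\to G_K\to1 .$$

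Fundamental groups do not see Frobenius. For $p>0$ we therefore write $\operatorname{Iso}_K(U,V)$ for the set of $K^{\rm perf}$-isomorphisms between the perfections of $U$ and $V$. It is non-empty exactly when $U^{(p^a)}\cong V^{(p^b)}$ over $K$ for some $a,b\geq 0$. For $p=0$ it denotes the set of $K$-isomorphisms. We call $U$ *isotrivial* if $p>0$ and $U_{\bar K}$ is defined over $\bar{\mathbb F}_p$.

### Previous results

Let $K$ be finitely generated over its prime field. Grothendieck's conjecture, in its isomorphism form, asks whether
$$\operatorname{Iso}_K(U,V)\longrightarrow \operatorname{Isom}_{G_K}(\Pi_U,\Pi_V)/\operatorname{Inn}(\Delta_V)\tag{1}$$
is bijective. In characteristic $0$, Mochizuki [Mo] proved this even for $\mathbb L=\{\ell\}$. His proof uses Hodge theory over $\ell$-adic fields, which is unavailable in characteristic $p$.

In characteristic $p$, isotrivial curves must be excluded, because profinite powers of Frobenius can give non-geometric automorphisms. The strongest results I know are the following.

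* Stix [S1, S2] proved the conjecture for non-isotrivial curves and the full tame fundamental group.
* Tsujimura [Ts] extended this to sets $\mathbb L$ containing all but finitely many primes.
* Over finite fields, Saïdi and Tamagawa [ST1, ST2] treated the set of all primes different from $p$, and then certain other infinite sets. They raise the question of a pro-$\ell$ version in [ST2, Remark 0.3(ii)].
* Yamaguchi [Y1, Y2] proved finite-step solvable versions. In characteristic $p$ these also use infinitely many primes.

### New results

**Theorem A.** *Let $K$ be finitely generated over $\mathbb F_p$, and let $U,V$ be hyperbolic curves over $K$, proper or affine, with $U$ not isotrivial. Then (1) is bijective for every non-empty set $\mathbb L$ of primes not containing $p$. In particular it is bijective for $\mathbb L=\{\ell\}$, for any prime $\ell\neq p$.*

The theorem says nothing about curves over finite fields, or about homomorphisms that are not isomorphisms.

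Fix a prime $\ell\ne p$. From now on $X,Y$ denote smooth projective geometrically connected curves, $J_X$ is the Jacobian, and $H_1(X)=T_\ell J_X$. "Non-hyperelliptic" includes the condition that the genus is at least $3$.

**Theorem B.** *Let $X,Y$ be non-hyperelliptic curves over an algebraically closed field of characteristic different from $\ell$, with $X$ not isotrivial. Let $\alpha:H_1(X)\to H_1(Y)$ be an isomorphism of $\mathbb Z_\ell$-modules. Suppose that, for every finite cyclic quotient $G$ of $H_1(Y)$, the corresponding étale $G$-covers of $X$ and $Y$ have $G$-equivariantly isogenous Jacobians. Then there is a unique $u\in\operatorname{Iso}(X,Y)$ with $u_*=\pm\alpha$.*

No compatibility between the isogenies is assumed.

**Corollary C** (Voloch's conjecture [Vo, Conjecture 2.1]). *Let $X,Y$ be complex curves of genus at least $2$, and let $\varphi$ be an isomorphism between their topological fundamental groups. Suppose that, for every finite quotient $G$, the corresponding $G$-covers have $G$-equivariantly isogenous Jacobians. Then $\varphi$ is induced by an isomorphism $X\to Y$, up to an inner automorphism.*

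Previously there were an analogue over finite fields, due to Booher and Voloch, and results for sufficiently general curves; see [Vo, §§2–3].

**Corollary D.** *Let $X,Y$ be non-hyperelliptic curves over a finitely generated field $K$ of characteristic different from $\ell$, with $X$ not isotrivial. Take $\mathbb L=\{\ell\}$, and let $\Pi^{\rm met}$ be the quotient of $\Pi$ by the second derived subgroup of $\Delta$. Then every $G_K$-isomorphism $\Pi_X^{\rm met}\to\Pi_Y^{\rm met}$ agrees on $H_1$, up to sign, with a unique element of $\operatorname{Iso}_K(X,Y)$.*

This appears to be new even over number fields. Mochizuki's pro-$\ell$ result [Mo, Theorem 18.1] uses five solvable steps. In positive genus, Yamaguchi's metabelian theorem [Y2] uses all primes in the abelianization.

### Method

The starting point is Stix's proof that a family of curves with trivial outer monodromy is constant [S3, §4]. The monodromy controls the Jacobians of all covers up to isogeny. Following Raynaud [R1] and Tamagawa [Ta], one chooses covers whose new parts are ordinary, and for these the isogeny class constrains the deformation of the curve.

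We apply this idea to two curves at once. An isogeny between ordinary new parts gives a linear relation between the first-order deformation classes of $X$ and $Y$. The same relation holds for all Frobenius iterates of these classes. As the cover varies, the classes lie in the twisted cohomology of the difference surfaces $X-X$ and $Y-Y$, placed in one abelian variety. A Fourier–Mukai argument shows that no such relation exists unless the two surfaces coincide.

The use of the Fourier–Mukai transform together with the Cartier operator is due to Hacon and Patakfalvi [HP]. Proposition 3.2 is in the spirit of their work and of Baudin [Ba], but we prove it directly.

Besides standard facts on curves and abelian varieties, we use the following results.

**(R)** For a curve of genus at least $2$ over an algebraically closed field of characteristic $p$, the Frobenius map $H^1(L)\to H^1(L^p)$ is bijective for general $L\in\operatorname{Pic}^0$ [R1, Théorème 4.1.1].

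**(T)** For abelian varieties $A,A'$ over a finitely generated field $K$ of characteristic different from $\ell$, we have $\operatorname{Hom}_K(A,A')\otimes\mathbb Z_\ell=\operatorname{Hom}_{G_K}(T_\ell A,T_\ell A')$. This is due to Tate, Zarhin, Mori and Faltings; see [Za] and [FW, Ch. VI].

**(M)** Let $\mathcal P$ be the Poincaré bundle on $A\times\hat A$. Then $R\mathrm{pr}_{\hat A*}\mathcal P$ is the skyscraper sheaf $k(0)$ in degree $\dim A$ [Mum, §13]. If $N$ is ample on $\hat A$, the pullback of $(\mathrm{pr}_{A*}(\mathcal P\otimes N))^\vee$ under $\phi_N:\hat A\to A$ is a direct sum of copies of an ample line bundle [Muk, Proposition 3.11].

## 2. Difference surfaces

In §§2–4, $k$ is algebraically closed of characteristic $p>0$, and $X,Y$ are non-hyperelliptic curves over $k$. "General" means "in some dense open set".

We write $F$ for absolute Frobenius and $C$ for the Cartier operator. Let $\mathcal E$ be a vector bundle on a smooth projective variety of dimension $m$. Serre duality satisfies
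$$\langle Cs,y\rangle^p=\langle s,Fy\rangle\qquad\big(s\in H^0(\omega\otimes F^*\mathcal E),\ y\in H^m(\mathcal E^\vee)\big).\tag{2}$$
We also note that
$$F:H^1(X,\omega_X^{-j})\to H^1(X,\omega_X^{-pj})\ \text{ is injective for } j\ge1.\tag{3}$$
Indeed, the kernel is $H^0((F_*\mathcal O/\mathcal O)\otimes\omega_X^{-j})$, which the exterior derivative embeds in $H^0(\omega_X^{1-pj})=0$.

Let $A$ be an abelian variety, and let $i_X:J_X\to A$ and $i_Y:J_Y\to A$ be homomorphisms with finite kernels. Put
$$S_X=X\times X,\qquad d_X:S_X\to A,\quad (x,x')\mapsto i_X(x-x'),\qquad Z_X=d_X(S_X),$$
and similarly for $Y$.

**Lemma 2.1.**

(a) *The map $d_X$ is generically injective, and the diagonal is the only curve it contracts.*

(b) *If $Z_X=Z_Y$, then there is $u\in\operatorname{Iso}(X,Y)$ with $i_X=\pm\, i_Y\circ u_*$ on $J_X(k)$.*

*Proof.* (a) Since $X$ is not hyperelliptic, the difference map $S_X\to J_X$ is injective and immersive off the diagonal. So it is birational onto its image $D$.

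Suppose $D+a=D$. Translation by $a$ lifts to a birational self-map of $S_X$. This is an automorphism, because $S_X$ embeds in an abelian variety. It takes the diagonal to a curve contracted to $a$, so $a=0$. Hence $D\cap(D+a)$ has dimension at most $1$ for each of the finitely many non-zero points $a\in\ker i_X$. This proves (a).

(b) By (a), both $k(S_X)$ and $k(S_Y)$ are purely inseparable over $k(Z_X)$. Put $Y'=Y^{(p^n)}$ with $n$ large, and identify $Y'(k)$ with $Y(k)$. We obtain a dominant, generically injective rational map $h:S_X\to Y'\times Y'$. It is a morphism, because the target embeds in an abelian variety, and $d_Yh=d_X$ on points.

Every morphism $X\times X\to Y'$ factors through a projection. Indeed, as a map to $J_{Y'}$ it has the form $\phi_1(x)+\phi_2(x')$. If both terms were non-constant, $Y'$ would be stable under infinitely many translations.

So, up to exchanging the factors, $h=u\times v$ with $u,v:X\to Y'$ purely inseparable. The image of the diagonal is contracted by $d_Y$, so $u=v$. Thus $i_X(x-x')=\pm i_Y(u(x)-u(x'))$, with a fixed sign. ∎

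**Lemma 2.2.** *Write $S=S_X$ and $d=d_X$. For every effective divisor $D$ on $S$, there is an $e$ such that $C^e:F^e_*d_*(\omega_S(-D))\to d_*\omega_S$ is surjective.*

*Proof.* Let $S\xrightarrow{b}\bar S\to A$ be the Stein factorization. It suffices to prove the statement for $b$. This map contracts the diagonal $E$ to a point $o$ and is an isomorphism elsewhere.

Put $\mathcal K_j=b_*(\omega_S(-jE))$ for $j\ge0$. The bundles $\omega_S(-jE)|_E=\omega_X^{j+2}$ have no $H^1$. The theorem on formal functions therefore gives $R^1b_*(\omega_S(-jE))=0$, so
$$\mathcal K_j/\mathcal K_{j+1}=H^0(X,\omega_X^{j+2}).$$
It also shows that the $\mathcal K_j$ define the $\mathfrak m_o$-adic topology on the stalk of $\mathcal K_0$ at $o$. Consequently:

$(*)$ a coherent subsheaf of $\mathcal K_0$ which equals $\mathcal K_0$ away from $o$ contains some $\mathcal K_j$.

In local coordinates $x,z$ with $E=\{z=0\}$, we have
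$$C\big(z^{pj+p-1}f(x)\,dx\wedge dz\big)=z^j\,C(f\,dx)\wedge dz .$$
Thus $C$ maps $\mathcal K_{pj+p-1}$ into $\mathcal K_j$, and $\mathcal K_{pj+p}$ into $\mathcal K_{j+1}$. The induced map on quotients is the Cartier operator
$$H^0(\omega_X\otimes\omega_X^{p(j+1)})\to H^0(\omega_X\otimes\omega_X^{j+1}),$$
which is surjective by (2) and (3).

Using this in all degrees at least $j$, we get $C(\mathcal K_{pj+p-1})+\mathcal K_i=\mathcal K_j$ for every $i\ge j$. By $(*)$, it follows that $C(\mathcal K_{pj+p-1})=\mathcal K_j$. Hence $C^e(\mathcal K_{p^e-1})=\mathcal K_0$ for all $e$.

Since $S$ is smooth, $C^{e_0}:F^{e_0}_*(\omega_S(-D))\to\omega_S$ is surjective for large $e_0$. (It suffices that $p^{e_0}$ exceed the multiplicity of $D$ at every point.) By $(*)$, the sheaf $C^{e_0}(b_*(\omega_S(-D)))$ contains some $\mathcal K_{p^{e_1}-1}$. Take $e=e_0+e_1$. ∎

## 3. Frobenius-stable subbundles

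Call $L\in\operatorname{Pic}^0(X)$ *ordinary* if $L^p$ is non-trivial and both maps $F:H^1(L^{\pm1})\to H^1(L^{\pm p})$ are bijective. By (R), a general $L$ is ordinary. For ordinary $L$, the map $C:H^0(\omega_X\otimes L^p)\to H^0(\omega_X\otimes L)$ is bijective by (2).

Put
$$Q_X(L)=H^2(S_X,L\boxtimes L^{-1})=H^1(L)\otimes H^1(L^{-1})=\operatorname{Hom}\big(H^0(\omega_X\otimes L),H^1(L)\big).$$
In the last description, Frobenius $Q_X(L)\to Q_X(L^p)$ is
$$v\longmapsto F\circ v\circ C.\tag{4}$$
It is bijective when $L$ is ordinary.

Keep the notation of §2, and assume that $\hat A$ has a principal polarization $\theta$. The duals of $i_X,i_Y$ are surjections from $\hat A$ to $\operatorname{Pic}^0(X)$ and $\operatorname{Pic}^0(Y)$. We write them as $L\mapsto L_X$ and $L\mapsto L_Y$, so that $d_X^*L=L_X\boxtimes L_X^{-1}$.

For ample line bundles $M,N$ on $\hat A$, define vector bundles on $A$ by
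$$\mathcal M=(\mathrm{pr}_{A*}(\mathcal P\otimes M))^\vee,\qquad \mathcal N=(\mathrm{pr}_{A*}(\mathcal P\otimes N))^\vee .$$
Evaluation at $L\in\hat A(k)$ gives a map $\mathcal M^\vee\to L$, defined up to a scalar. We regard it as a section $m_L\in H^0(\mathcal M\otimes L)$. Define $n_L\in H^0(\mathcal N\otimes L)$ in the same way.

Part (a) of the next lemma is a variant of the Mumford–Kempf lemma on multiplication of sections.

**Lemma 3.1.**

(a) *Let $q=p^r$. As $L$ runs through any dense open subset of $\hat A$, the sections $m_{L^{-q}}\otimes F^{r*}n_L$ span $H^0(A,\mathcal M\otimes F^{r*}\mathcal N)$.*

(b) *Let $N=\theta^a$ with $p\nmid a$. For every coherent sheaf $\mathcal G$ on $A$, we have $H^1(\mathcal G\otimes F^{r*}\mathcal N)=0$ for $r\gg0$.*

*Proof.* (a) Let $f:A\to A'=A^{(q)}$ be relative Frobenius, and denote Frobenius twists by primes. Then $F^{r*}\mathcal N=f^*\mathcal N'$, $F^{r*}n_L=f^*n_{L'}$ and $f^*L'=L^q$.

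Let $n=\dim A$. By Serre duality, we must show that a class
$$\gamma\in H^n(A,\mathcal M^\vee\otimes f^*\mathcal N'^\vee)$$
is zero if it pairs to zero with all the given sections.

Define $\mu:\hat A\times\hat A'\to\hat A$ by $\mu(L_1,L')=L_1\otimes f^*L'$. This map is smooth, and its kernel is isomorphic to $\hat A'$. Ample line bundles on abelian varieties have no higher cohomology, so the group above equals
$$H^n\big(A\times\hat A\times\hat A',\ (1\times\mu)^*\mathcal P\otimes(M\boxtimes N')\big).$$
Now push forward along $A$. By (M) and flat base change, this group is $H^0(\ker\mu,M\boxtimes N')$.

Top cohomology commutes with base change. So the value of $\gamma$ at $(L^{-q},L')\in\ker\mu$ is its restriction to the corresponding copy of $A$, an element of $H^n(A,\mathcal O)\cong k$. That restriction is the pairing of $\gamma$ with $m_{L^{-q}}\otimes f^*n_{L'}$. Hence $\gamma$ vanishes on a dense subset of the reduced scheme $\ker\mu$, and $\gamma=0$.

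(b) The degree of $\phi_N$ is prime to $p$. So the cohomology group is a direct summand of the cohomology of the pullback under $\phi_N$. Apply (M) and Serre vanishing. ∎

Let $S=S_X\sqcup S_Y$, and let $d:S\to A$ be given by $d_X$ and $d_Y$. The coherent sheaf $\mathcal Q=R^2\mathrm{pr}_{\hat A*}(d\times1)^*\mathcal P$ splits as $\mathcal Q_X\oplus\mathcal Q_Y$. Its fibre at $L$ is $Q_X(L_X)\oplus Q_Y(L_Y)$.

**Proposition 3.2.** *Assume $Z_X\ne Z_Y$. Let $\mathcal W$ be a subbundle of $\mathcal Q$ over a dense open set, with $F\mathcal W(L)\subset\mathcal W(L^p)$ for general $L$. If both projections of $\mathcal W$ are generically non-zero, then $\mathcal W=\mathcal Q$ generically.*

*Proof.* Suppose not. By symmetry we may assume that $\mathcal W$ does not generically contain $\mathcal Q_X$. Then there are rational sections
$$\xi(L)\in\mathcal W(L),\qquad \eta(L)\in\mathcal W(L^{-1})^\perp\subset H^0(S,\omega_S\otimes d^*L),$$
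both with generically non-zero $X$-component.

*Step 1: clearing denominators.* After multiplying $\eta$ by a section of a suitable ample $M$, we have
$$\eta\in H^0(S\times\hat A,\ \omega_S\otimes\mathcal P\otimes M)=\operatorname{Hom}(\mathcal M,d_*\omega_S),\qquad\eta(L)=\eta(m_L).$$
Likewise we may assume $\xi\in H^0(\mathcal Q\otimes N)$, where $N=\theta^a$ with $a$ large and prime to $p$. By Serre vanishing and the Leray spectral sequence, $\xi$ lifts to a class
$$\xi\in H^2(S\times\hat A,\ \mathcal P\otimes N)=H^2(S,d^*\mathcal N^\vee),\qquad \xi(L)=n_L\,\xi .$$

*Step 2: orthogonality.* Let $q=p^r$. For general $L$ we have $F^r\xi(L)\in\mathcal W(L^q)$, so
$$0=\langle\eta(L^{-q}),F^r\xi(L)\rangle=\big\langle\eta(m_{L^{-q}}\otimes F^{r*}n_L),\,F^{r*}\xi\big\rangle .$$
By Lemma 3.1(a),
$$F^{r*}\xi\ \perp\ \eta\big(H^0(\mathcal M\otimes F^{r*}\mathcal N)\big)\qquad\text{for all }r\ge0.\tag{5}$$

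Let $\mathcal I_e\subset d_*\omega_S$ be the image of $C^e\circ F^e_*\eta:F^e_*\mathcal M\to d_*\omega_S$. Thus $\mathcal I_{e+1}=C(\mathcal I_e)$. Fix $e$, and apply Lemma 3.1(b) to the kernel of $F^e_*\mathcal M\to\mathcal I_e$. For $r\gg0$ we obtain a surjection
$$H^0(\mathcal M\otimes F^{(r+e)*}\mathcal N)=H^0(F^e_*\mathcal M\otimes F^{r*}\mathcal N)\longrightarrow H^0(\mathcal I_e\otimes F^{r*}\mathcal N).$$
By (2), and by (5) with $r+e$ in place of $r$,
$$F^{r*}\xi\ \perp\ H^0(\mathcal I_e\otimes F^{r*}\mathcal N)\qquad\text{for }r\gg0.\tag{6}$$

*Step 3: some $\mathcal I_e$ contains $d_*\omega_{S_X}$.* Let $z$ be the generic point of $Z_X$. Since $z\notin Z_Y$, the stalk $(d_*\omega_S)_z$ is a one-dimensional vector space over $k(S_X)$.

By Lemma 2.1(a), $k(S_X)^{p^e}\subset k(Z_X)$ for large $e$. The identity $hC^e(s)=C^e(h^{p^e}s)$ then shows that $(\mathcal I_e)_z$ is a $k(S_X)$-subspace.

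This subspace is non-zero. Indeed, $C^e\eta(L^{p^e})$ is a section of $\mathcal I_e\otimes L$. For general $L$ its $X$-component is non-zero, because $C^e$ is dual to a bijective Frobenius map between spaces $Q_X$.

Thus $\mathcal I_e\cap d_*\omega_{S_X}$ equals $d_*\omega_{S_X}$ at $z$. It therefore contains $d_*(\omega_{S_X}(-D))$, where $D$ is the pullback of a suitable hypersurface of $A$ not containing $Z_X$. By Lemma 2.2, $\mathcal I_{e'}\supset d_*\omega_{S_X}$ for some $e'\ge e$.

*Step 4: conclusion.* By Step 3, (6) and Serre duality on $S_X$, the $X$-component of $F^{r*}\xi$ is zero for some $r$. So the $X$-component of $F^r\xi(L)$ is zero for all $L$. For general $L$, the map $F^r$ is injective on $Q_X(L_X)$. This contradicts the choice of $\xi$. ∎

## 4. The deformation class

Let $R$ be either $k[[t]]$, or $W(k)$ with $p$ odd. Let $\pi$ be $t$ or $p$ respectively, and let $\sigma$ be the automorphism of $R$ that lifts Frobenius and fixes $\pi$.

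Let $\mathscr Z$ be a smooth $R$-scheme with special fibre $Z$. Locally, $F_Z$ lifts to a $\sigma$-linear endomorphism of $\mathscr Z\otimes R/\pi^2$. The differences of such lifts define a class
$$c(\mathscr Z)\in H^1(Z,F^*T_Z).$$
For $R=W(k)$, this is the class of Deligne and Illusie [DI]. For $R=k[[t]]$, it is up to sign the Frobenius pullback of the Kodaira–Spencer class. To see this, use the lifts $a+bt\mapsto a^p+b^pt$ in local trivializations.

The class is functorial. For an $R$-morphism $h:\mathscr Z\to\mathscr Z'$, the classes $c(\mathscr Z)$ and $c(\mathscr Z')$ have the same image in $H^1(Z,F^*h^*T_{Z'})$. Indeed, the failure of $h$ to commute with local lifts is a cochain bounding their difference. Hence the $p$-linear map
$$\kappa:H^0(Z,\Omega^1)\to H^1(Z,\mathcal O),\qquad s\mapsto c(\mathscr Z)\cup F^*s,$$
commutes with pullback by $R$-morphisms.

For a curve of genus at least $2$, the class $c$ is non-zero in two cases.

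* **$R=k[[t]]$ and the Kodaira–Spencer class is non-zero.** This follows from (3).
* **$R=W(k)$.** A lift $\phi$ of Frobenius modulo $p^2$ would give a non-zero map $d\phi/p:\omega^p\to\omega$, which is impossible by degree. This observation is Raynaud's [R2].

Now fix a non-zero $c_X\in H^1(X,\omega_X^{-p})$. For $L\in\operatorname{Pic}^0(X)$, define
$$\kappa_L:H^0(\omega_X\otimes L)\to H^1(L^p),\qquad s\mapsto c_X\cup s^p.$$
For ordinary $L$, put $\tau_X(L)=F^{-1}\circ\kappa_L$. This map is $k$-linear, so it is an element of $Q_X(L)$.

**Lemma 4.1.** *The map $\kappa_L$ is non-zero for general $L$.*

*Proof.* Let $g\geq3$ be the genus, let $T=X^{2g-2}$, and let $\mathcal D\subset X\times T$ be the universal divisor. Put $\mathcal E=\omega_X^{-1}\otimes F_*\mathcal O_X$, so that $c_X\in H^1(X,\mathcal E)$.

Since $h^0(\mathcal O_X(x))=1$ for all $x$, we have $\mathrm{pr}_{X*}\mathcal O(\mathcal D)=\mathcal O_X$. By the Leray spectral sequence, the image $c'$ of $c_X$ in $H^1(X\times T,\mathcal E(\mathcal D))$ is non-zero.

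For $D\in T$, put $L_D=\omega_X^{-1}(D)$. Let $T^\circ$ be the open set where $L_D^p$ is non-trivial. Its complement is a finite union of fibres of $T\to\operatorname{Pic}^{2g-2}(X)$, each of dimension at most $g-1$. So the complement has codimension at least $g-1\ge2$, and $c'$ remains non-zero on $X\times T^\circ$.

Over $T^\circ$, the direct image of $\mathcal E(\mathcal D)$ vanishes, and its first higher direct image is a vector bundle with fibres $H^1(L_D^p)$. So $c'$ is a non-zero section of this bundle. Its value at $D$ is $\kappa_{L_D}$ applied to the canonical section of $\omega_X\otimes L_D=\mathcal O(D)$. Since $D\mapsto L_D$ is surjective, the lemma follows. ∎

Fix also a non-zero $c_Y$. For $L=(L_X,L_Y)$ with both entries ordinary, write $\tau(L)=(\tau_X(L_X),\tau_Y(L_Y))$.

**Proposition 4.2.** *Let $B\subset\operatorname{Pic}^0(X)\times\operatorname{Pic}^0(Y)$ be an abelian subvariety that surjects onto both factors. Then one of the following holds.*

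(i) *There are $u\in\operatorname{Iso}(X,Y)$ and $\varepsilon=\pm1$ with $L_X=u^*L_Y^{\varepsilon}$ for all $L\in B[\ell^\infty]$.*

(ii) *There is an $r_0$ such that, for general $L\in B$, the elements $F^{-r}\tau(L^{p^r})$ with $0\le r\le r_0$ span $Q_X(L_X)\oplus Q_Y(L_Y)$.*

*Proof.* Let $\mathbb K$ be the perfect closure of $k(B)$. We view its elements as functions on dense open subsets of $B(k)$.

All the cohomology groups in question are fibres of vector bundles on a dense open subset of $B$. The maps $F$ and $\kappa_L$ are induced in families by the absolute Frobenius of $X\times B$ and $Y\times B$. In rational frames they therefore have the form $v\mapsto P(L)v^{(p)}$, where $P$ is a matrix of rational functions and $v^{(p)}$ is the coordinatewise $p$-th power.

Let $\mathbf Q$ be the finite-dimensional $\mathbb K$-space of sections of $Q_X\oplus Q_Y$ whose coordinates lie in $\mathbb K$. Then $\tau\in\mathbf Q$, and the formula
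$$(\Phi v)(L)=F^{-1}v(L^p)$$
defines an operator on $\mathbf Q$. It is semilinear for the field endomorphism $h\mapsto(h\circ[p])^{1/p}$, and its matrix is invertible. So it preserves linear independence.

Let $W$ be the $\mathbb K$-span of the $\Phi^r\tau$ for $r\geq 0$. Finitely many of them span it. Since $\Phi$ takes a basis of $W$ to a basis of $W$, we have $FW(L)=W(L^p)$ for general $L$. By Lemma 4.1, both projections of $W$ are non-zero.

Since $[p^e]^*k(B)\subset k(B)^{p^e}$, a basis of $W$ becomes rational after pullback by $[p^e]$ for large $e$. Compose $[p^e]$ with an isogeny $\hat A\to B$ from a principally polarized abelian variety [Mum, §23]. The pullback of $W$ is then an algebraic subbundle of $\mathcal Q$ over a dense open subset of $\hat A$, and we are in the situation of §3.

If $Z_X\neq Z_Y$, Proposition 3.2 gives $W=\mathbf Q$, which is (ii).

If $Z_X=Z_Y$, Lemma 2.1(b) gives $i_X=\varepsilon\, i_Yu_*$ on Tate modules. Dually, $L_X=u^*L_Y^\varepsilon$ on $\hat A[\ell^\infty]$. This group surjects onto $B[\ell^\infty]$, so (i) holds. ∎

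## 5. Proof of Theorem B

### Ordinary new parts

We continue over $k$. Identify $\operatorname{Pic}^0(X)[\ell^\infty]$ with the group of finite-order characters $\chi:H_1(X)\to k^\times$. If $L$ corresponds to $\chi$, the associated cyclic cover $X'\to X$ has group $G=H_1(X)/\ker\chi$. Its structure sheaf is $\bigoplus_{j\bmod |G|}L^j$, and $G$ acts on $L^j$ through $\chi^j$.

Let $\mathbf e\in\mathbb Z[1/\ell][G]$ be the idempotent belonging to the faithful characters. The *new part* of $J_{X'}$ is the image of $|G|\mathbf e$.

Call $L$ *good* if every generator of $\langle L\rangle$ is ordinary. In that case $F$ is bijective on $\mathbf eH^1(\mathcal O_{X'})$, so the new part is an ordinary abelian variety.

Say that a subset of $\Gamma\cong(\mathbb Q_\ell/\mathbb Z_\ell)^{2g}$ has *density one* if its proportion in $\Gamma[n]$ tends to $1$ as $n\to\infty$ through powers of $\ell$.

**Lemma 5.1.**

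(a) *The good elements have density one in $\operatorname{Pic}^0(X)[\ell^\infty]$.*

(b) *If $\Gamma$ is a Zariski dense subgroup of an abelian variety, then every density-one subset of $\Gamma$ is Zariski dense.*

*Proof.* (a) This is Raynaud's counting argument [R1, §4.3]. The non-ordinary bundles lie in a divisor $D$. Fix a very ample class $H$. For each $n$, choose $g-1$ members of $|H|$ through $0$ whose intersection with $[n]D$ is finite. Their pullbacks under $[n]$ meet $D$ in a finite set containing all the $n$-torsion points of $D$. So there are at most $n^{2g-2}(H^{g-1}\cdot D)$ such points.

Every $n$-torsion point that is not good is a multiple of one of these. Hence only $O(n^{2g-1})$ of the $n^{2g}$ points are not good.

(b) Suppose the subset lies in a proper closed set $Z$. Since $\Gamma$ is dense, the $\Gamma$-translates of $Z$ have empty intersection. By noetherianity, finitely many of them already do. But a finite intersection of density-one sets has density one. ∎

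### The local statement

**Proposition 5.2.** *Let $\mathscr X,\mathscr Y$ be smooth projective curves over $R$ with non-hyperelliptic special fibres $X,Y$. Assume $c(\mathscr X)\neq0$ and $c(\mathscr Y)\ne0$. Let $\alpha:H_1(X)\to H_1(Y)$ be an isomorphism. Suppose that corresponding cyclic étale $\ell$-power covers of $\mathscr X$ and $\mathscr Y$ always have equivariantly isogenous Jacobians over $R$. Then $\alpha=\pm u_*$ for some $u\in\operatorname{Iso}(X,Y)$.*

*Proof.* Let
$$\Gamma=\{(\alpha^*L_Y,L_Y):L_Y\in\operatorname{Pic}^0(Y)[\ell^\infty]\},$$
and let $B$ be its Zariski closure. Since $\Gamma$ is divisible, $B$ is connected. It surjects onto both factors. Apply Proposition 4.2 with $c_X=c(\mathscr X)$ and $c_Y=c(\mathscr Y)$. Case (i) gives the result, so we assume (ii) and derive a contradiction.

By Lemma 5.1, there is $L=(L_X,L_Y)\in\Gamma$ with both entries good for which the spanning statement in (ii) holds. Let $G$ and $\chi$ be the associated group and character. Let $\mathscr J,\mathscr J'$ be the Jacobians of the two $G$-covers over $R$.

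*Step 1: a homomorphism not divisible by $p$.* The ring $\Lambda=\mathbf e\,\mathbb Z[1/\ell][G]$ is a cyclotomic ring in which $p$ is unramified. Let $\mathfrak p$ be the kernel of $\chi:\Lambda\to k$. The module
$$H=\mathbf e\operatorname{Hom}_G(\mathscr J,\mathscr J')[1/\ell]$$
is finitely generated and torsion-free over $\Lambda$, and it is non-zero by hypothesis. So $H/\mathfrak pH$ is a non-zero direct summand of $H/pH$. Choose $f\in H\setminus pH$ with $\mathfrak pf\subset pH$.

*Step 2: $f$ is non-zero on the cohomology of the special fibre.* Since $f\notin pH$, the map $f:\mathbf e\mathscr J[p]\to\mathbf e\mathscr J'[p]$ is non-zero. By ordinarity, both group schemes are extensions of a power of $\mathbb Z/p$ by a power of $\mu_p$.

Suppose $f$ vanished on the multiplicative subgroups and on the étale quotients. It would then come from a homomorphism $(\mathbb Z/p)^h\to\mu_p^h$ over $R$. Every such homomorphism is zero, because $\mu_p(R)=\{1\}$.

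So $f$ is non-zero on the multiplicative or on the étale part, and this remains true on the special fibre. There, the multiplicative part is detected by the Lie algebra, and the étale part by the Lie algebra of the dual. Hence $f^*$ is non-zero on $H^0(\Omega^1)\oplus H^1(\mathcal O)$.

*Step 3: a linear relation.* Abel–Jacobi maps over $R$ identify these cohomology groups with those of the covers, compatibly with $G$, $F$, $C$ and $\kappa$. The map $f^*$ commutes with all four. The class $c$ of an étale cover is the pullback of the class of the base. So $\kappa$ restricts on the eigenspaces to the maps $\kappa_{L_X^j}$ and $\kappa_{L_Y^j}$.

Since $\mathfrak p$ kills $f^*$, this map is supported on the eigenspaces of the characters $\chi^{p^r}$. Write its components as
$$a_r:H^1(L_Y^{p^r})\to H^1(L_X^{p^r}),\qquad b_r:H^0(\omega_Y\otimes L_Y^{p^r})\to H^0(\omega_X\otimes L_X^{p^r}).$$
The maps $F$ and $C$ are bijections between consecutive eigenspaces and commute with $f^*$. Therefore $(a_0,b_0)\ne(0,0)$.

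By (4), each component of $F^{-r}\tau(L^{p^r})$ is the composite $F^{-r-1}\circ\kappa\circ C^{-r}$. So each of these elements $(v_X,v_Y)$ satisfies
$$a_0\circ v_Y=v_X\circ b_0 .$$
By (ii), this linear relation holds on all of $Q_X(L_X)\oplus Q_Y(L_Y)$. Taking $v_X=0$ gives $a_0=0$, and taking $v_Y=0$ gives $b_0=0$. This is a contradiction. ∎

### Uniqueness

Over an algebraically closed field of characteristic $p>0$, an element $u\in\operatorname{Iso}(X,Y)$ is an isomorphism $X^{(p^a)}\cong Y$ for some $a\in\mathbb Z$. It multiplies the Weil pairing on $H_1$ by $p^a$.

In any characteristic, an element of $\operatorname{Iso}(X,X)$ acting by $\pm1$ on $H_1$ is therefore an automorphism of $X$. It acts by $\pm1$ on $J_X$, hence trivially on the canonical image of $X$. So it is the identity. This proves uniqueness in Theorem B.

For existence, choose a finitely generated field $K_0$ over which $X$ and $Y$ are defined. The covers, and all homomorphisms between their Jacobians, are defined over the separable closure $K_s$ of $K_0$.

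### Existence in characteristic $p$

Put $k=\bar K_0$. A derivation $\partial$ of $K_s$ gives a ring homomorphism
$$K_s\to k[t]/t^2,\qquad x\mapsto x+t\,\partial x.$$
It lifts to $K_s\to R=k[[t]]$, because $K_s$ is formally smooth over $\mathbb F_p$. The base change of $X$ to $R$ has special fibre $X_k$. Its Kodaira–Spencer class is $\mathrm{KS}_X(\partial)$, which depends linearly on $\partial$.

*We may assume $\mathrm{KS}_X\neq0$.* Choose a level-$\ell^2$ structure on $X$. Let $K_1\subset K_s$ be the residue field of the resulting point of the fine moduli scheme. The map $\mathrm{KS}_X$ vanishes exactly when all derivations kill $K_1$, that is, when $K_1\subset K_s^p$. In that case $X=X_1^{(p)}$ for a curve $X_1/K_s$.

Replacing $X$ by $X_1$ changes neither the hypothesis nor the conclusion, since relative Frobenius induces equivariant isogenies on the Jacobians of all covers. The process stops, because $\bigcap_nK_s^{p^n}=\bar{\mathbb F}_p$ and $X$ is not isotrivial.

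*The curve $Y$ is not isotrivial.* Choose $\partial$ with $\mathrm{KS}_X(\partial)\ne0$. By Lemmas 4.1 and 5.1, there is a good $L$ on $X$ with $\kappa_L\ne0$. Let $P/K_s$ be the corresponding new part. It is ordinary.

If $Y$ were isotrivial, $P$ would be isogenous to an ordinary abelian variety defined over $\bar{\mathbb F}_p$. Over $k$, a finite subgroup scheme of such a variety is the product of an étale and a multiplicative subgroup, so it too is defined over $\bar{\mathbb F}_p$. Hence $P$ would be isomorphic to a variety defined over $\bar{\mathbb F}_p$, first over $k$ and therefore over $K_s$.

Then $P_R$ would be constant, and $\kappa$ would vanish on the forms pulled back from $P$. These include $H^0(\omega_X\otimes L)$, because $P$ is a direct factor of the Jacobian up to $\ell$-power isogeny. This contradicts $\kappa_L\neq0$.

We may therefore also assume $\mathrm{KS}_Y\ne0$. A vector space is not the union of two proper subspaces, so there is a $\partial$ for which both Kodaira–Spencer classes are non-zero. Proposition 5.2 now gives $u$.

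### Existence in characteristic $0$

Choose a smooth $\mathbb Z[1/2\ell]$-algebra $R_0$ with fraction field $K_0$, over which $X,Y$ have smooth models with non-hyperelliptic fibres. After localizing $R_0$, we may assume that the scheme of isomorphisms between the models is finite étale, possibly empty.

Let $s$ be a closed point of $\operatorname{Spec}R_0$, of residue characteristic $p$, and put $k=\bar{\mathbb F}_p$. Lift $s$ to an injection $R_0\to W(k)$, by sending étale coordinates to algebraically independent lifts. Extend this injection to algebraic closures of the fraction fields.

The $\ell$-power covers extend to étale covers over $W(k)$. The Galois group of $W(k)[1/p]$ acts trivially on the $\ell$-adic Tate modules of their Jacobians. So the given isogenies are defined over $W(k)[1/p]$, and they extend over $W(k)$.

Proposition 5.2 gives $u_s\in\operatorname{Iso}(X_k,Y_k)$ with $u_{s*}=\pm\alpha$. In particular, $\alpha$ multiplies the Weil pairing by an integral power of $p$. This factor depends only on $\alpha$, and the argument applies to two different primes $p$. So the factor is $1$, and $u_s$ is an isomorphism of curves.

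The scheme of isomorphisms is finite étale. So $u_s$ lifts to $W(k)$, and the lift is defined over $\bar K_0$. It induces $\pm\alpha$. This proves Theorem B. ∎

## 6. Fundamental groups

Fix $\ell\in\mathbb L$. Let $\tilde U$ denote the universal pro-$\mathbb L$ cover of $U_{\bar K}$, replaced by its perfection if $p>0$.

**Proposition 6.1.** *Let $U,V$ be hyperbolic curves over an algebraically closed field, with $U$ not isotrivial, and let $\alpha:\Delta_U\to\Delta_V$ be an isomorphism. For an open normal subgroup $\Delta'\subset\Delta_U$, let $X',Y'$ be the smooth compactifications of the covers given by $\Delta'$ and $\alpha(\Delta')$. Suppose that, for every such $\Delta'$:*

(a) *$\alpha$ induces an isomorphism $H_1(X')\to H_1(Y')$;*

(b) *$J_{X'}$ and $J_{Y'}$ are $\Delta_U/\Delta'$-equivariantly isogenous.*

*Then there is a unique $\alpha$-equivariant isomorphism $\tilde U\to\tilde V$ over the base field.*

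*Proof.* Call $\Delta'$ *deep* if $G=\Delta_U/\Delta'$ surjects onto $(\mathbb Z/\ell^2)^2$ and both covers have ramification index at least $4$ over every cusp. Deep subgroups are cofinal, because $\Delta_U^{\rm ab}$ has rank at least $2$ and the inertia groups at cusps are infinite.

Let $\Delta'$ be deep. We check the hypotheses of Theorem B for $X',Y'$.

* **The curves are non-hyperelliptic.** They have genus at least $2$ by Riemann–Hurwitz. If one were hyperelliptic, the quotient of $G$ by a central subgroup of order at most $2$ would embed in $\mathrm{PGL}_2$. A finite subgroup of $\mathrm{PGL}_2$ whose order is invertible in the field has cyclic or Klein four abelianization. This is incompatible with $G\twoheadrightarrow(\mathbb Z/\ell^2)^2$.
* **The curve $X'$ is not isotrivial.** Otherwise the $G$-action, the quotient and the branch locus would all be defined over $\bar{\mathbb F}_p$, and hence so would $U$.
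* **The isogenies exist.** Let $\Delta''\subset\Delta'$ define a cyclic étale cover of $X'$ of $\ell$-power degree. Apply (b) to an open normal subgroup of $\Delta_U$ contained in $\Delta''$, and pass to $\Delta''$-invariants.

Theorem B gives a unique $u'\in\operatorname{Iso}(X',Y')$ inducing $\pm\alpha$. For $\gamma\in G$, the map $\alpha(\gamma)^{-1}u'\gamma$ has the same property. So $u'$ is equivariant. It therefore preserves the cusps, which are the points with non-trivial stabilizer.

Let $\Delta''\subset\Delta'$ both be deep. Then $u''$ descends to an element of $\operatorname{Iso}(X',Y')$. This element induces $\pm\alpha$ on the image of $H_1(X'')$, which has finite index in $H_1(X')$. So it equals $u'$. The maps $u'$ thus form a compatible system, and their limit is the required isomorphism.

Finally, any $\alpha$-equivariant isomorphism $\tilde U\to\tilde V$ induces $\alpha$ on each $H_1(X')$. It is therefore unique, by the uniqueness in Theorem B. ∎

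**Proof of Theorem A.** Let $\alpha:\Pi_U\to\Pi_V$ be an isomorphism over $G_K$, and let $\Delta'\subset\Delta_U$ be open and normal. Choose an open subgroup $\Pi'\subset\Pi_U$ with $\Pi'\cap\Delta_U=\Delta'$ which centralizes $G=\Delta_U/\Delta'$. The groups $\Pi'$ and $\alpha(\Pi')$ define $G$-covers $U',V'$ over a finite extension $K'$ of $K$. The map $\alpha$ induces a $G\times G_{K'}$-equivariant isomorphism
$$H_1(U'_{\bar K},\mathbb Z_\ell)\to H_1(V'_{\bar K},\mathbb Z_\ell).$$

An open subgroup of $G_{K'}$ acts on the kernel of $H_1(U'_{\bar K},\mathbb Z_\ell)\to H_1(X')$ through the cyclotomic character. By the Weil bounds, no non-zero element of $H_1(X')$ has this property. So the Galois action determines the kernel, and (a) holds.

By (T), $\operatorname{Hom}_G(J_{X'},J_{Y'})\otimes\mathbb Z_\ell$ now contains an isomorphism of Tate modules. The determinant is a polynomial function on this module, so it is non-zero on some element of $\operatorname{Hom}_G(J_{X'},J_{Y'})$. That element is an isogeny, which proves (b).

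Let $\tilde u:\tilde U\to\tilde V$ be given by Proposition 6.1. For $\gamma\in\Pi_U$, the map $\alpha(\gamma)^{-1}\tilde u\gamma$ is again $\bar K$-linear and equivariant for $\alpha|_{\Delta_U}$. By uniqueness it equals $\tilde u$. So $\tilde u$ descends to an element of $\operatorname{Iso}_K(U,V)$ inducing $\alpha$. This proves that (1) is surjective.

Two elements of $\operatorname{Iso}_K(U,V)$ with the same image lift to isomorphisms $\tilde U\to\tilde V$ that are equivariant for the same $\alpha$. These coincide by Proposition 6.1, so (1) is injective. ∎

**Proof of Corollary C.** Take for $\mathbb L$ the set of all primes, and for $\alpha$ the profinite completion of $\varphi$. Condition (a) of Proposition 6.1 is automatic for proper curves, and (b) is the hypothesis. We obtain an isomorphism $u:X\to Y$ such that $u_*^{-1}\varphi$ becomes inner on the profinite completion.

Surface groups are conjugacy separable [Ste], so $u_*^{-1}\varphi$ preserves every conjugacy class. By [Gr], an automorphism of a surface group with this property is inner. ∎

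**Proof of Corollary D.** Let $\Delta'\subset\Delta_X$ be an open normal subgroup with cyclic quotient. Its commutator subgroup contains the second derived subgroup of $\Delta_X$. So $\Pi_X^{\rm met}$ determines $H_1(X')$, together with the actions of $\Delta_X/\Delta'$ and of an open subgroup of $G_K$. As in the proof of Theorem A, (T) supplies the isogenies needed in Theorem B.

We obtain a unique $u$ over $\bar K$ inducing the given map on $H_1$ up to sign. That map is $G_K$-equivariant, so $u$ is Galois invariant by uniqueness. Hence $u\in\operatorname{Iso}_K(X,Y)$. ∎
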